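\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\title[A power saving in restricted QUE]{A power saving in restricted quantum unique ergodicity without the Lindel\"of hypothesis}
\author{Claude}
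\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be an even Hecke--Maass cusp form for the modular group with spectral parameter $T$. Sun and Zhang deduced from the generalized Lindel\"of hypothesis that the mass of $u$ equidistributes on the imaginary axis with a power saving. We prove such a saving unconditionally for all but $O(Y^\eps)$ of the forms with $T\le Y$. The main step is a subconvex bound for the second moment of $L(1/2+it,u)$ over short intervals around $t=T$, valid with only $O(\log\log Y)$ exceptions. Under the Lindel\"of hypothesis we also extend their error term $O(T^{-1/4+\eps})$ from a fixed smooth weight to all intervals in $[T^{-1/4},T^{1/4}]$.
\end{abstract}
\maketitle

\section{Introduction}

Write $X=\Gamma\backslash\HH$ for the modular surface, with $\Gamma=\mathrm{PSL}_2(\ZZ)$ and $\dd\mu=y^{-2}\dd x\dd y$. By a \emph{form} we mean a real even Hecke--Maass cusp form $u$ on $X$, taken up to sign, with $\int_Xu^2\dd\mu=1$. Its Laplace eigenvalue is $\Lambda=1/4+T^2$. For a compact interval $K\subset(0,\infty)$, put
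\[
\cD_X(u)=\sup_{\mathcal B}\Big|\int_{\mathcal B}u^2\dd\mu-\frac3\pi\mu(\mathcal B)\Big|,\qquad
\cD_K(u)=\sup_{[a,b]\subset K}\Big|\int_a^bu(iy)^2\frac{\dd y}y-\frac6\pi\log\frac ba\Big|,
\]
where $\mathcal B$ runs over the injective geodesic balls of $X$. Quantum unique ergodicity (QUE), proved here by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound}, says that $\cD_X(u)\to0$. Young's conjecture \cite[Conjecture~1.1]{Young} is equivalent to the corresponding statement on the imaginary axis.

\begin{conjecture}\label{conj}
For each $K$, one has $\cD_K(u)\to0$ as $T\to\infty$.
\end{conjecture}

Sun and Zhang \cite{SZv} obtained equidistribution on the axis for a density-one family of forms. Lee \cite{Lee} found an asymptotic, for every form, for the part of the mass coming from a range of Fourier coefficients with $n\asymp T$. Under the generalized Lindel\"of hypothesis (GLH), an approach through periods was announced by Humphries \cite{Hum}, and Sun and Zhang \cite[Theorem~1.2]{SZ} proved
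\begin{equation}\label{eq:SZ}
\int_0^\infty\psi(y)u(iy)^2\frac{\dd y}y=\frac6\pi\int_0^\infty\psi(y)\frac{\dd y}y+O_{\psi,\eps}(T^{-1/4+\eps})
\end{equation}
for fixed $\psi\in C_c^\infty((0,\infty))$. For intervals they obtained the error $o(1)$.

Our first result gives a power saving with no hypothesis, outside a very thin set. For comparison, there are $\asymp Y^2$ forms with $T\le Y$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $\delta>0$ and a set of forms, with $O_\eps(Y^\eps)$ members in the range $T\le Y$, such that every form outside this set satisfies
\[
\cD_K(u)\ll_{K,\eps}T^{-\delta}\qquad\text{for all }K.
\]
\end{theorem}

This follows from a theorem of Humphries and Thorner \cite{HT} on $\cD_X(u)$ and the next result, which concerns an individual form. Consider the condition
\begin{equation}\label{eq:Z}
L(s,\sym^2u)\ne0\qquad\text{for }|s-1|\le C/\log T.\tag{$\mathrm Z_C$}
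\end{equation}
For fixed $C$ it fails for only $O_C(\log\log Y)$ forms with $T\le Y$ (Lemma~\ref{lem:count}).

\begin{theorem}\label{thm:transfer}
For every $\kappa>0$ there are $C,\delta>0$ with the following property. If $u$ satisfies \eqref{eq:Z} and $\cD_X(u)\le T^{-\kappa}$, then $\cD_K(u)\ll_{K,\kappa}T^{-\delta}$ for all $K$.
\end{theorem}

Thus, under \eqref{eq:Z}, any power saving on the surface passes to the geodesic. The substitute for the Lindel\"of bound on $L(s,u)$ is an estimate for
\[
\cM(H)=\int_{|t-T|\le H}|L(\tfrac12+it,u)|^2\dd t.
\]
The mean value theorem for Dirichlet polynomials gives $\cM(H)\ll T^\eps(TH)^{1/2}$, which just fails to be useful.

\begin{theorem}\label{thm:moment}
For every $\eta>0$ there are $C,\delta>0$ such that every form satisfying \eqref{eq:Z} has
\[
\cM(H)\ll_\eta(TH)^{1/2}T^{-\delta}\qquad(1\le H\le T^{1-\eta}).
\]
\end{theorem}

Finally, we strengthen \eqref{eq:SZ} under its own hypothesis.

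\begin{theorem}\label{thm:GLH}
Assume GLH. Uniformly for all forms and all $T^{-1/4}\le a<b\le T^{1/4}$,
\[
\int_a^bu(iy)^2\frac{\dd y}y=\frac6\pi\log\frac ba+O_\eps(T^{-1/4+\eps}).
\]
\end{theorem}

By partial integration this contains \eqref{eq:SZ}, and extends it to weights of bounded variation. It also gives equidistribution on shrinking segments of length $T^{-1/4+\eps}$. We do not prove Conjecture~\ref{conj} for every form unconditionally, and we do not improve the exponent $1/4$.

\medskip
\paragraph{\textbf{Outline of proof.}}
Section~\ref{sec:strip} compares the mass on the axis with the mass in a thin strip around it. The difference comes from frequencies near $\pm T$, which correspond to directions almost tangent to the axis. This obstruction is familiar from Christianson, Toth and Zelditch \cite{CTZ}. As in \cite{GRS,SZ}, the Mellin transform expresses it through $L(1/2+it,u)$.

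We bound $\cM(H)$ by the amplified pre-trace inequality of Iwaniec and Sarnak \cite{IS}, which was adapted to frequency-localized periods by Marshall \cite{Mar}. An amplifier of length $(T/H)^{1/2}$ only recovers the mean value bound. In the spirit of Duke, Friedlander and Iwaniec \cite{DFI}, we take it slightly longer, and must then find a saving in the new off-diagonal matrices. For these matrices, varying one diagonal entry dilates the test vector, while varying the other multiplies it by a nonlinear phase. Lemma~\ref{lem:key} plays the two operations against each other. Condition \eqref{eq:Z} is used only to make the amplifier large.

For Theorem~\ref{thm:GLH} we use strips of many widths, to show that the mass at a given angle cannot concentrate near an endpoint of the interval.

\section{Preliminaries}

We may assume throughout that $T$ is large. A factor $T^{o(1)}$ is one that is $O_\eps(T^\eps)$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. We put $e(x)=e^{2\pi ix}$ and $\widehat f(\sigma)=\int f(s)e^{-i\sigma s}\dd s$, and likewise in two variables.

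\subsection{Hecke--Maass forms}
Let $\lambda(n)$ be the Hecke eigenvalues of $u$. Put $L_u=L(1,\sym^2u)$, $S(x)=\sum_{n\le x}\lambda(n)^2$ and $\cK_r(y)=\cosh(\pi r)^{1/2}K_{ir}(2\pi y)$. Then
\begin{gather}
u(x+iy)=(2/L_u)^{1/2}\sum_{n\ne0}\lambda(|n|)\sqrt y\,\cK_T(|n|y)e(nx),\label{eq:Fourier}\\
L_u^{\pm1}\ll T^{o(1)},\qquad S(x)\ll_\eps x(xT)^\eps,\qquad|\lambda(p)|\le2p^{7/64}.\label{eq:coeff}
\end{gather}
These standard facts, which include the bounds of Hoffstein--Lockhart and Kim--Sarnak, are collected in \cite[Section~2.1]{SZ}. For $0<2\pi y\le3T/4$ one has (see \cite[Lemma~3.2]{SZ})
\begin{equation}\label{eq:Bessel}
\cK_T(y)=\frac{\sqrt\pi\,(\cos\Theta(y)+O(1/T))}{(T^2-4\pi^2y^2)^{1/4}},\qquad y\Theta'(y)=-\sqrt{T^2-4\pi^2y^2},
\end{equation}
with a real phase $\Theta$. This holds for any large real $T$.

Write $\cL(t)=L(\frac12+it,u)$ and $Q(t)=(1+|t-T|)(1+|t+T|)$. Fix a smooth dyadic partition of unity $W(\cdot/N)$, and put
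\[
P_N(t)=\sum_n\lambda(n)n^{-1/2-it}W(n/N).
\]
We apply Mellin inversion to the weight in the approximate functional equation \cite[Theorem~5.3, Proposition~5.4]{IK}. For $1\le H\le T$, $|t-T|\le2H$ and fixed $\eps,A>0$, this gives
\begin{equation}\label{eq:AFE}
|\cL(t)|^2\ll T^{o(1)}\sum_{\substack{N\le T^\eps\sqrt{TH}\\N\text{ dyadic}}}\int_\RR\frac{|P_N(t+v)|^2}{(1+|v|)^{A+2}}\dd v+T^{-A}.
\end{equation}
By the mean value theorem and \eqref{eq:coeff}, the integral of $|P_N|^2$ over an interval of length $H$ is $\ll T^{o(1)}(H+N)$. Hence
\begin{equation}\label{eq:convex}
\cM(H)\ll T^{o(1)}(TH)^{1/2}\qquad(1\le H\le T).
\end{equation}
Michel and Venkatesh \cite[Theorem~1.1]{MV} proved that, for an absolute $\delta_0\in(0,1/2)$,
\begin{equation}\label{eq:MV}
|\cL(t)|^2\ll Q(t)^{1/2-\delta_0}.
\end{equation}

\subsection{Effective QUE}
Under GLH, Watson's bound \cite{Wat}, as stated in \cite[Section~2.2]{SZ}, gives for all $f\in C_c^\infty(X)$
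\begin{equation}\label{eq:Watson}
\int_Xf\,(u^2-3/\pi)\dd\mu\ll T^{-1/2+o(1)}\|f\|_2^{1/2}(\|f\|_2+\|\nabla f\|_2)^{1/2}.
\end{equation}
At level one the lifts $\sym^2u$ are cuspidal on $\mathrm{GL}_3$, and they are pairwise distinct by \cite{Ram}. So \cite[Theorem~2.1]{HT} gives unconditionally, for $0<\eps\le1$,
\begin{equation}\label{eq:HT}
\#\{u:\ T\le Y,\ \cD_X(u)>T^{-\eps/10^{12}}\}\ll_\eps Y^\eps.
\end{equation}

\subsection{Zeros near $s=1$}

\begin{lemma}\label{lem:count}
For $Y\ge10$, condition \eqref{eq:Z} fails for $O_C(\log\log Y)$ forms with $T\le Y$.
\end{lemma}

\begin{proof}
By the log-free density estimate of Thorner and Zaman \cite{TZ}, the functions $L(s,\sym^2u)$ with $T\le Y$ have in total $O(Y^{c(1-\sigma)})$ zeros with $\Re s\ge\sigma\ge1/2$ and $|\Im s|\le1$, where $c$ is absolute. Taking $\sigma=1-2C/\log Y$ shows that there are $O_C(1)$ failures with $\sqrt Y<T\le Y$. Now sum over such ranges.
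\end{proof}

\begin{lemma}\label{lem:amp}
For each $\rho\in(0,1)$ there is $C$ such that \eqref{eq:Z} implies $S(x)\gg_\rho xT^{-\rho/2}$ for $1\le x\le T$.
\end{lemma}

\begin{proof}
Let $\varrho$ run over the nontrivial zeros of $L(s,\sym^2u)$. The logarithm of $\zeta(s)L(s,\sym^2u)$ has nonnegative Dirichlet coefficients. Hadamard factorization therefore gives
\[
\sum_\varrho\Re\frac1{1+r-\varrho}\le\frac1r+O(\log T)\qquad(0<r\le1).
\]
As in Linnik's lemma, it follows that $O(r\log T)$ zeros have $|\varrho-1|\le r$, for $1/\log T\le r\le1$. Combining this with the usual count of more distant zeros and with \eqref{eq:Z}, we get
\[
\sum_\varrho|\varrho-1|^{-2}\ll C^{-1}\log^2T+\log T.
\]

Put $\ell=\frac\rho4\log T$, and fix a smooth $\phi\ge0$ supported in $[1/2,1]$ with integral $1$. The explicit formula reads
\[
\sum_p\frac{(\lambda(p)^2-1)\log p}p\,\phi\Big(\frac{\log p}\ell\Big)=-\ell\sum_\varrho\int\phi(v)e^{(\varrho-1)\ell v}\dd v+O(1),
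\]
where higher prime powers are absorbed by the Kim--Sarnak bound. Each integral is $O(\ell^{-2}|\varrho-1|^{-2})$, so the right side is $O(\ell\rho^{-2}C^{-1})+o(\ell)$. For $C$ large, the prime number theorem now gives
\[
\sum_p\frac{\lambda(p)^2\log p}p\,\phi\Big(\frac{\log p}\ell\Big)\ge\frac\ell2.
\]
Hence $\sum_{P<p\le2P}\lambda(p)^2\gg P/\log P$ for some $P$ with $T^{\rho/8}\ll P\le T^{\rho/4}$. Any single prime contributes only $O(P^{7/32})$. Summing over products of $j=\lfloor\log x/\log2P\rfloor\ll_\rho1$ distinct primes from this range, we find $S(x)\gg(P/\log P)^j\gg xT^{-\rho/2}$.
\end{proof}

\section{Decomposition of the restriction integral}\label{sec:strip}

\subsection{Separation of variables}
Use the coordinates $z=e^s(\sin\omega+i\cos\omega)$, in which $\dd\mu=\sec^2\omega\dd s\dd\omega$. Put
\[
F(s)=u(ie^s),\qquad I(\psi)=\int_\RR\psi F^2\dd s,\qquad U(t,\omega)=\int_\RR u(z)e^{-its}\dd s,\qquad U(t)=U(t,0).
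\]
The function $u$ is even in $s$ and in $\omega$, and it decays rapidly in $s$. So $U$ is real, and $U(t,\omega)=U(t)\varphi_t(\omega)$, where
\[
\varphi_t''+q_t\varphi_t=0,\qquad q_t(\omega)=\Lambda\sec^2\omega-t^2,\qquad\varphi_t(0)=1,\quad\varphi_t'(0)=0.
\]
By \eqref{eq:Fourier} and analytic continuation,
\[
U(t,\omega)=(8/L_u)^{1/2}(\cos\omega)^{it}\cL(-t)\int_0^\infty y^{-1/2-it}\cK_T(y)\cos(2\pi y\tan\omega)\dd y.
\]
This has two consequences:
\begin{align}
U(t)^2&\ll T^{o(1)}|\cL(t)|^2Q(t)^{-1/2}e^{-\pi\max(0,|t|-T)},\label{eq:U0}\\
\int_{-1}^1U(t,\omega)^2\dd\omega&\ll T^{-1+o(1)}|\cL(t)|^2.\label{eq:U1}
\end{align}
The first is Stirling's formula for the Mellin transform of $\cK_T$. For the second, the part $y\le1$ of the integral is $O(T^{-1/2})$ by \eqref{eq:Bessel}. To the rest we apply Plancherel's theorem in $\tan\omega$. The required bound $\int_1^\infty\cK_T^2\dd y/y\ll T^{-1}\log T$ follows from \eqref{eq:Bessel} and $\int_0^\infty\cK_T^2\dd y=\pi/8$.

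\subsection{Tangential and transversal frequencies}
Let $10\le R\le T^{1/4}$. Define
\[
\nu_t=\sqrt{\Lambda-t^2},\qquad\cT_R=\{t:\ t^2\le\Lambda-T^2/R^2\}.
\]
Put $w_R(t)=T/(R\nu_t)\le1$ on $\cT_R$, and $w_R(t)=1$ elsewhere. Our errors are measured by
\begin{equation}\label{eq:E}
\cE(R)=\frac1R+\sup_{1\le H\le T}\min\Big(1,\frac{\sqrt{T/H}}R\Big)\frac{\cM(H)}{\sqrt{TH}}.
\end{equation}

\begin{lemma}\label{lem:tangent}
We have
\[
\int_\RR w_R(t)U(t)^2\dd t+R\int_{|\omega|\le1/R}\int_{t\notin\cT_R}U(t,\omega)^2\dd t\dd\omega\ll T^{o(1)}\cE(R).
\]
\end{lemma}

\begin{proof}
For the first term, use \eqref{eq:U0} and split $\bigl||t|-T\bigr|$ dyadically. In the second term $|t|\ge T-T/R^2$, and \eqref{eq:U1} handles $|t|\le T+100T/R^2$. For larger $|t|$ we have $q_t\le-t^2/R^2$ on $[0,2/R]$. There $\varphi_t$ is positive and increasing, and
\[
\varphi_t(\omega+1/R)\ge\cosh(t/R^2)\varphi_t(\omega)\qquad(0\le\omega\le1/R).
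\]
By \eqref{eq:U1} and \eqref{eq:MV}, these $t$ contribute negligibly.
\end{proof}

\begin{lemma}\label{lem:WKB}
Let $t,t'\in\cT_R$ with $|t-t'|\le T^{1/2}$. Let $k\in C^1(\RR)$ be supported in $[-1/R,1/R]$, with $|k|\le R$ and $|k'|\le R^2$. Then
\[
2\int k\varphi_t\varphi_{t'}\dd\omega=\int k(\omega)\cos((\nu_t-\nu_{t'})\omega)\dd\omega+O\big(\sqrt{w_R(t)w_R(t')}\big).
\]
\end{lemma}

\begin{proof}
The hypotheses give $\nu_t\asymp\nu_{t'}$. Write $w=w_R(t)$, and note that $R/\nu_t\le w$. On the support of $k$,
\[
q_t=\nu_t^2+\Lambda\tan^2\omega=\nu_t^2(1+O(w^2)),\qquad q_t^{(j)}\ll\nu_t^2R^j\quad(j=1,2).
\]
So the error-control integral $\int|q_t^{-1/4}(q_t^{-1/4})''|\dd\omega$ is $O(R/\nu_t)$. Since $q_t'(0)=0$, the Liouville--Green approximation \cite[Chapter~6]{Olver} gives
\[
\varphi_t=(\nu_t^2/q_t)^{1/4}\cos S_t+O(w),\qquad S_t(\omega)=\int_0^\omega\sqrt{q_t}.
\]
In the product, the term with $\cos(S_t+S_{t'})$ contributes $O(R/\nu_t)$ by partial integration. For the other term we have
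\[
(S_t-S_{t'})'=(\nu_t-\nu_{t'})G,\qquad G=\frac{\nu_t+\nu_{t'}}{\sqrt{q_t}+\sqrt{q_{t'}}}=1+O(w),\qquad G\asymp1.
\]
The substitution $\tilde\omega=\int_0^\omega G=\omega+O(w/R)$ makes the phase exactly $(\nu_t-\nu_{t'})\tilde\omega$. The new amplitude is $k(\tilde\omega)+O(wR)$ on an interval of length $O(1/R)$, which proves the lemma.
\end{proof}

\subsection{Comparison with a strip}
Let $\cT=\cT_{T^{1/4}}$. For a function $A(\sigma,\xi)$ put
\[
\cQ(A)=\frac1{4\pi^2}\iint_{\cT^2}U(t)U(t')A(t'-t,\nu_t-\nu_{t'})\dd t\dd t'.
\]

\begin{proposition}\label{prop:compare}
Let $20\le R\le T^{1/4}$. Let $\beta\ge0$ be integrable, with $\int_{|\sigma|>T^{1/2}}\beta$ negligible. The following hold up to an error $O(T^{o(1)}(1+\|\beta\|_1)\cE(R))$.
\begin{enumerate}
\item[(a)] If $\psi$ is Schwartz and $|\widehat\psi|\le\beta$, then $I(\psi)=\cQ(\widehat\psi(\sigma))$.
\item[(b)] Let $\Phi(s,\omega)\in C_c^\infty$ be even in $\omega$ and supported in $|\omega|\le1/R$. Suppose that its Fourier transform $\Phi_1(\sigma,\omega)$ in $s$ satisfies $|\Phi_1|\le R\beta(\sigma)$ and $|\partial_\omega\Phi_1|\le R^2\beta(\sigma)$. Then $2\iint\Phi u^2\dd s\dd\omega=\cQ(\widehat\Phi)$.
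\end{enumerate}
\end{proposition}

\begin{proof}
Fourier inversion gives
\begin{align*}
I(\psi)&=\frac1{4\pi^2}\iint U(t)U(t')\widehat\psi(t'-t)\dd t\dd t',\\
\iint\Phi u^2\dd s\dd\omega&=\frac1{4\pi^2}\iiint U(t,\omega)U(t',\omega)\Phi_1(t'-t,\omega)\dd\omega\dd t\dd t'.
\end{align*}
In these integrals and in $\cQ$, the pairs with $|t-t'|>T^{1/2}$ contribute negligibly. If $|t-t'|\le T^{1/2}$ and one of $t,t'$ lies outside $\cT_R$, then both lie outside $\cT_{R/2}$. Such pairs contribute an acceptable error, by $2|xy|\le x^2+y^2$ and Lemma~\ref{lem:tangent} with $R/2$. This proves (a). For (b), apply Lemma~\ref{lem:WKB} to the remaining pairs with $k=\Phi_1(t'-t,\cdot)/\beta(t'-t)$, and sum the errors by Lemma~\ref{lem:tangent}.
\end{proof}

Fix an even $k\in C_c^\infty((-1,1))$ with integral $1$.

\begin{corollary}\label{cor:strip}
Let $20\le R\le T^{1/4}$ and $1\le B\le R$. Suppose that $\psi\in C_c^\infty(\RR)$ satisfies $\widehat\psi(\sigma)\ll_AT^{o(1)}(1+|\sigma|/B)^{-A}$ for all $A$. Then
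\[
I(\psi)=2\iint\psi(s)Rk(R\omega)u^2\dd s\dd\omega+O(T^{o(1)}B^2\cE(R)).
\]
\end{corollary}

\begin{proof}
For distinct $t,t'\in\cT$,
\begin{equation}\label{eq:mediant}
\frac{\nu_t-\nu_{t'}}{t'-t}=\frac{t+t'}{\nu_t+\nu_{t'}}.
\end{equation}
Thus $\widehat k((\nu_t-\nu_{t'})/R)-1\ll(1+|t-t'|)\sqrt{w_R(t)w_R(t')}$. Now subtract the two parts of Proposition~\ref{prop:compare} and use Lemma~\ref{lem:tangent}.
\end{proof}

\section{Reduction of the second moment}\label{sec:reduction}

Fix $0<\eta<1/2$. There is $\rho\in(0,\eta/60]$, depending only on $\eta$, such that
\begin{equation}\label{eq:vdC}
\sum_{a\asymp D}(a-x)^{i\tau}\ll D\big(|\tau|^{-1}+T^{-5\rho}\big)\qquad(D\ge T^{\eta/3},\ |x|\le1,\ 0<|\tau|\le T).
\end{equation}
Here $a$ runs over the integers of an interval with endpoints of order $D$. When $|\tau|$ is at most a small multiple of $D$, this is the Kusmin--Landau inequality. Otherwise take the least $j\ge2$ with $|\tau|\le D^{j-1/2}$. Then $j\ll1/\eta$, and the $j$th derivative of the phase has order between $D^{-3/2}$ and $D^{-1/2}$. Van der Corput's test \cite[Theorem~5.13]{Tit} then saves a power of $D$ that depends only on $j$.

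In this section and the next, let $\eps=\rho/10$ and
\begin{equation}\label{eq:params}
T^\eta\le H\le T^{1-\eta},\qquad T^{-\eps}\le\frac N{\sqrt{TH}}\le T^\eps,\qquad Z=T^\rho\sqrt{T/H},\qquad\vartheta=\frac HN.
\end{equation}
Both $\vartheta$ and $N/T$ are at most $T^{-\eta/3}$. We shall prove the following for every form.

\begin{proposition}\label{prop:amp}
With these parameters,
\[
\int_{H/2\le|\tau|\le3H}|P_N(T+\tau)|^2\dd\tau\ll\frac{T^{1+o(1)}}{S(Z)}.
\]
\end{proposition}

By duality, it suffices to prove the same bound for $|\Sigma|^2$, where
\[
\Sigma=\sum_n\lambda(n)n^{-iT}\alpha(n),\qquad\alpha(\xi)=\xi^{-1/2}W(\xi/N)\int g(\tau)\xi^{-i\tau}\dd\tau,
\]
and $g$ is supported in $H/2\le|\tau|\le3H$ with $\|g\|_2=1$. Plancherel's theorem gives $\|\alpha\|_2\ll1$.

\subsection{An integral over $\HH$}
Fix a nonzero smooth $W_1\ge0$ supported in $[1,2]$. For $\xi\asymp N$ and $|r-T|\le H^{1/2}$, put
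\[
m_r(\xi)=\int_0^\infty W_1(y/\xi)e^{-i\Theta(y)}\cK_r(y)\frac{\dd y}y.
\]
By \eqref{eq:Bessel}, $\xi^jm_r^{(j)}(\xi)\ll_jT^{-1/2}$. Also $|m_T(\xi)|\asymp T^{-1/2}$, because $2e^{-i\Theta}\cos\Theta=1+e^{-2i\Theta}$ and the oscillating term contributes $O(T^{-3/2})$. Define
\[
\Psi(x+iy)=\sqrt y\,W_1(y)\int_0^\infty\frac{\alpha(\xi)}{m_T(\xi)}\xi^{-iT}e^{-i\Theta(\xi y)}e(-\xi x)\dd\xi.
\]
Then \eqref{eq:Fourier} and Fourier inversion give
\[
\int_\HH u\Psi\dd\mu=(2/L_u)^{1/2}\,\Sigma.
\]
The derivatives of $T\log\xi+\Theta(\xi y)$ with respect to $\log\xi$ are $O(N^2/T)$. So each partial integration in $\xi$ gains a factor $(\vartheta+N/T)/|x|$, and $\Psi\ll_A(T|x|)^{-A}$ for $|x|\ge1$. We may therefore pass between $\Psi$ and $\Psi_0=\Psi\mathbf 1_{|x|\le1}$ at negligible cost.

Let $P(z,x)=\Im z/|z-x|^2$. The Fourier transform of $P^{1/2+ir}$ is a $K$-Bessel function, and one obtains
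\[
v_r(x):=\int_\HH\Psi(z)P(z,x)^{1/2+ir}\dd\mu(z)=c_r\int_0^\infty\xi^{i(r-T)}\frac{m_r(\xi)}{m_T(\xi)}\alpha(\xi)e(-\xi x)\dd\xi,\qquad|c_r|=2.
\]
Thus $\|v_r^{(j)}\|_2\ll_jN^j$. After the definition of $\alpha$ is inserted, the phase is $(r-T-\tau)\log\xi-2\pi\xi x$, where $|r-T-\tau|\asymp H$. By partial integration, $v_r$ and its derivatives are $O_A(T^{-A}(1+|x|)^{-A})$ unless $|x|\asymp\vartheta$. A smooth cutoff therefore changes $v_r$ negligibly in $L^2$ and produces a function $v$ such that
\begin{equation}\label{eq:v}
v\text{ is supported in }|x|\asymp\vartheta,\qquad\|v^{(j)}\|_2\ll_jN^j.
\end{equation}
Moreover, $v^*(\xi)=\int v(x)e(\xi x)\dd x$ is $O_A(T^{-A}(1+|\xi|)^{-A})$ unless $\xi\asymp N$.

\subsection{Amplification}
Let $h_0\ge0$ be an even Schwartz function with $h_0(0)=1$ and compactly supported Fourier transform. Put $h(r)=(h_0(r-T)+h_0(r+T))^2$. Then $h\ge0$ on $\RR\cup i\RR$, and $h(T)\ge1$. The associated point-pair invariant \cite[Chapter~1]{Iw} is supported at bounded distance and equals
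\begin{equation}\label{eq:kernel}
k_h(z,z')=\frac1{2\pi^2}\int_0^\infty h(r)\,r\tanh(\pi r)\int_\RR P(z,x)^{1/2+ir}P(z',x)^{1/2-ir}\dd x\dd r.
\end{equation}

Let $\mathsf T_n$ be the Hecke operators, normalized by $\mathsf T_nu=\lambda(n)u$. Put $x_l=\lambda(l)\mathbf 1_{l\le Z}$. The Hecke relations give
\[
\Big(\sum_lx_l\mathsf T_l\Big)^2=\sum_{n\le Z^2}y_n\mathsf T_n,\qquad y_n=\sum_{j\ge1}\sum_{l_1l_2=n}x_{jl_1}x_{jl_2}.
\]
By Minkowski's inequality and the divisor bound,
\begin{equation}\label{eq:y}
\|y\|_2\ll T^{o(1)}\sum_j\sum_lx_{jl}^2\ll T^{o(1)}S(Z).
\end{equation}
The product of $\sum y_n\mathsf T_n$ with convolution by $k_h$ is a positive operator on $L^2(X)$. It has $u$ as an eigenfunction, with eigenvalue at least $S(Z)^2$. Testing it on the periodization of $\Psi_0$ gives
\[
S(Z)^2\Big|\int_\HH u\Psi_0\dd\mu\Big|^2\le\sum_n\frac{y_n}{\sqrt n}\sum_{\gamma\in G_n}\iint\Psi_0(z)\overline{\Psi_0(z')}k_h(z,\gamma z')\dd\mu(z)\dd\mu(z').
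\]
Here $G_n$ consists of the integer matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $n$, modulo $\pm1$, whose entries are at most $C_0\sqrt n$ in absolute value. For a suitable absolute $C_0$, no other matrices contribute.

There are $T^{O(1)}$ terms. We replace $\Psi_0$ by $\Psi$ and insert \eqref{eq:kernel}. The range $|r-T|>H^{1/2}$ is negligible, and $\int_0^\infty h(r)r\dd r\ll T$. Since $P(\gamma z,\gamma x)\gamma'(x)=P(z,x)$, we obtain
\begin{equation}\label{eq:reduced}
S(Z)^2|\Sigma|^2\ll1+T^{1+o(1)}\sup_{|r-T|\le H^{1/2}}\Big|\sum_n\frac{y_n}{\sqrt n}\sum_{\gamma\in G_n}J(\gamma)\Big|,
\end{equation}
where
\[
J(\gamma)=\int_\RR v(\gamma x)\overline{v(x)}\,\gamma'(x)^{1/2+ir}\dd x.
\]
The replacement of $v_r$ by $v$ is justified because $J$ is a matrix coefficient of a unitary operator on $L^2(\RR)$.

\section{Estimation of the matrix sums}

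Fix $r$, and restrict to $D^2\le n<4D^2$ with $1\le D\le Z$ dyadic. If $J(\gamma)\ne0$, then $x$ and $\gamma x$ are both $O(\vartheta)$ for some $x$. This forces
\begin{equation}\label{eq:b}
|b|\ll\vartheta D\le T^{\rho+\eps}.
\end{equation}
Hence $ad=n(1+o(1))$, and we may take $a$ and $d$ positive and of order $D$.

\begin{lemma}\label{lem:upper}
The matrices with $c=0$ contribute $O(T^{o(1)}\|y\|_2)$ to the sum in \eqref{eq:reduced}.
\end{lemma}

\begin{proof}
By \eqref{eq:b} we may let $b$ run over $\ZZ$. Poisson summation gives
\[
\Big|\sum_bJ(\gamma)\Big|\ll D\sum_{j\in\ZZ}|v^*(aj)v^*(dj)|\le D\sqrt{V_aV_d},\qquad V_a=\sum_j|v^*(aj)|^2.
\]
The decay of $v^*$, the divisor bound and Parseval's identity on $\RR/\ZZ$ give $\sum_{a\asymp D}V_a\ll T^{o(1)}$. By Cauchy--Schwarz, $\sum_{a,d}|y_{ad}|\sqrt{V_aV_d}\ll T^{o(1)}\|y\|_2$.
\end{proof}

Now let $c\ne0$. We integrate the factor $(cx+d)^{-1-2ir}$ in $J(\gamma)$ by parts. By \eqref{eq:v}, each step gains $ND/(T|c|)$. So $J(\gamma)$ is negligible unless
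\begin{equation}\label{eq:c}
1\le|c|\le T^\eps DN/T\le T^{\rho+2\eps}.
\end{equation}
In that case $D\ge T^{\eta/2-2\eps}\ge T^{\eta/3}$ and $|bc/d|\le1$.

\begin{lemma}\label{lem:key}
For fixed $b,c$ satisfying \eqref{eq:b} and \eqref{eq:c},
\[
\sum_{a,d\asymp D}|J(\gamma)|^2\ll D^2T^{-5\rho}.
\]
\end{lemma}

\begin{proof}
\emph{Separation of $a$.} Put $p=c/d$, $\xi=x/(1+px)$ and $\mu=(a-bc/d)/d$. Then $\gamma x=b/d+\mu\xi$, and
\[
J(\gamma)=\mu^{1/2+ir}\int g_d(\mu\xi)\overline{f_d(\xi)}\dd\xi,\qquad g_d(\xi)=v(b/d+\xi),\quad f_d(\xi)=v(x)(1+px)^{1+2ir}.
\]
The functions $f_d$ and $g_d$ do not depend on $a$, and both have norm $\|v\|_2\ll1$. Write $f^\pm(t)=\int_0^\infty f(\pm\xi)\xi^{-1/2-it}\dd\xi$. Since $\vartheta N=H$ and $T|p|\vartheta\ll T^\eps H$, we have $\|(\xi\partial_\xi)^jf_d\|_2\ll_j(T^\eps H)^j$. Hence $f_d^\pm$ has negligible $L^2$ norm on $|t|>H_1:=T^{2\eps}H$. By the Mellin--Plancherel formula,
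\begin{equation}\label{eq:Mellin}
|J(\gamma)|\le\sum_\pm\Big|\int_{-H_1}^{H_1}E_d^\pm(t)(a-bc/d)^{it}\dd t\Big|+O(T^{-A}),\qquad E_d^\pm=d^{-it}g_d^\pm\overline{f_d^\pm}.
\end{equation}
Fix a sign. Let $M_d$ be the maximum of $|f_d^\pm|$ on $[-H_1,H_1]$, attained at $t_d$.

\emph{The sum over $a$.} We have $\|E_d^\pm\|_1\ll1$. On a subinterval of $[-H_1,H_1]$ of length $2T^{5\rho}$, the integral of $|E_d^\pm|$ is $O(T^{5\rho/2}M_d)$. Square the integral in \eqref{eq:Mellin}, call the two variables $t,t'$, and sum over $a$. We use \eqref{eq:vdC} when $|t-t'|>T^{5\rho}$ and the trivial bound otherwise. The result is
\begin{equation}\label{eq:asum}
\ll D\big(T^{-5\rho}+T^{5\rho/2}M_d\big).
\end{equation}

\emph{The sum over $d$.} Substituting $x=\pm e^s$, we find
\[
f_d^\pm(t_d)=\int|x|^{1/2}v(x)\,e_d(s)\dd s,\qquad e_d(s)=(1+px)^{-1/2}e^{i\phi_d(s)},
\]
where $\phi_d(s)=-t_ds+(2r+t_d)\log(1+px)$. The integral is over an interval of bounded length that does not depend on $d$. On it $px=o(1)$, and
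\[
\phi_d''(s)=(2r+t_d)\frac{px}{(1+px)^2}.
\]
Let $d'\ne d$. The terms containing $2r$ contribute to $\phi_d''-\phi_{d'}''$ an amount of exact order $T\vartheta|c||d-d'|/D^2$. Those containing $t_d,t_{d'}$ contribute $O(H_1\vartheta|c|/D)$. This is of smaller order, since $H_1D/T\le T^{2\eps+\rho-\eta/2}$. The second derivative test gives
\[
\int e_d\overline{e_{d'}}\dd s\ll\frac D{\sqrt{T\vartheta|d-d'|}}.
\]
We bound the norm of the Gram matrix of the $e_d$ by its largest absolute row sum. Since $T\vartheta/D\ge HT^{-\rho-\eps}\ge T^{\eta/2}$, this yields
\[
\sum_dM_d^2\ll1+D\Big(\frac D{T\vartheta}\Big)^{1/2}\ll DT^{-\eta/4}.
\]
Thus $\sum_dM_d\ll DT^{-\eta/8}$. As $\rho\le\eta/60$, summing \eqref{eq:asum} over $d$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
There are $O(T^{2\rho+3\eps})$ pairs $(b,c)$ satisfying \eqref{eq:b} and \eqref{eq:c}. For each of them, the divisor bound gives $\sum_{a,d}|y_{ad-bc}|^2\ll T^{o(1)}\|y\|_2^2$. By Cauchy--Schwarz and Lemma~\ref{lem:key}, the matrices with $c\ne0$ contribute
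\[
\ll T^{2\rho+3\eps-5\rho/2+o(1)}\|y\|_2\ll\|y\|_2
\]
to the sum in \eqref{eq:reduced}. Add Lemma~\ref{lem:upper}, sum over $D$, and use \eqref{eq:y}. This gives $S(Z)^2|\Sigma|^2\ll T^{1+o(1)}S(Z)$, as required.
\end{proof}

\section{Short segments under GLH}\label{sec:GLH}

In this section we assume GLH and put $R=T^{1/4}$. Fix a new small $\eps>0$, and write $A_1\lesssim A_2$ for $A_1\ll_\eps T^{O(\eps)}A_2$. By \eqref{eq:E} and \eqref{eq:U0}, we have $\cE(R')\lesssim1/R'$ for $10\le R'\le R$, and $\|F\|_2^2\lesssim1$. Every centre $s_0$ below satisfies $|s_0|\le\log R+O(1)$.

\begin{lemma}\label{lem:Watson}
Let $20\le R'\le R$. Let $\Phi$ be smooth and supported in $|s|\le\log R+O(1)$, $|\omega|\le1/R'$, with $\Phi\lesssim R'$ and $\nabla\Phi\lesssim R'^2$. Then $\iint\Phi\,(u^2-3/\pi)\dd s\dd\omega\lesssim1/R$.
\end{lemma}

\begin{proof}
Modulo integer translations, a $\Gamma$-orbit has $O(1)$ points of height at least $1/2$. The half $s\ge0$ of the strip has width $O(R/R')$ in $x$, and $z\mapsto-1/z$ exchanges the two halves. So each orbit meets the strip in $O(R/R')$ points. Applying \eqref{eq:Watson} to the periodization of $\Phi\cos^2\omega$ gives the bound $T^{-1/2}(R/R')^{1/2}R'\le1/R$, up to a factor $T^{O(\eps)}$.
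\end{proof}

Choose $B_0=2^{-j}R$ in $[T^\eps,2T^\eps)$. A \emph{wave of bandwidth $B$} is a function $\psi_0(B(s-s_0))$, where $\widehat\psi_0$ is supported in $1/2\le|\sigma|\le2$ and satisfies $\widehat\psi_0^{(j)}\ll_j1$ for all $j$. Fix a smooth even $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\begin{lemma}\label{lem:local}
Let $G\ge0$ and $m,B>0$. Suppose that $\int G\lesssim m$, and that $\int\psi G\lesssim m/B'$ for all waves $\psi$ of bandwidth $B'$ with $B_0\le B'\le B$. Then $\int_{|s-s_0|\le1/B}G\lesssim m/B$.
\end{lemma}

\begin{proof}
Fix $f\ge\mathbf 1_{[-1,1]}$ with $\widehat f\in C_c^\infty((-1/2,1/2))$. Split the Fourier transform of $f(B(s-s_0))$ by means of
\[
1=\phi(\sigma/B_0)+\sum_{B'=2B_0,4B_0,\dots}\big(\phi(\sigma/B')-\phi(2\sigma/B')\big).
\]
The first piece has supremum norm $O(B_0/B)$. Every other nonzero piece has $B'\le B$ and equals $B'/B$ times a wave of bandwidth $B'$. Integrate against $G$.
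\end{proof}

\begin{proposition}\label{prop:wave}
Every wave $\psi$ of bandwidth $B\in[B_0,R]$ satisfies $I(\psi)\lesssim1/R$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\RR)$ be fixed and even. We first show that
\begin{equation}\label{eq:slice}
\cQ\big(\widehat\psi(\sigma)\chi(\theta\xi/\sigma)\big)\lesssim\theta/B\qquad(B/R\le\theta\le1).
\end{equation}
Put $R'=B/\theta\in[B,R]$. The argument of $\cQ$ is the Fourier transform of
\[
\Phi(s,\omega)=R'\Phi_0(B(s-s_0),R'\omega),\qquad\widehat\Phi_0(\sigma,\xi)=\widehat\psi_0(\sigma)\chi(\xi/\sigma).
\]
The function $\Phi_0$ is uniformly Schwartz, even in its second variable, and of mean zero. Cut $\Phi$ off smoothly to $|s-s_0|\le1$ and $|\omega|\le T^{\eps/2}/R'$. This changes $\widehat\Phi$ negligibly. Proposition~\ref{prop:compare}(b) and Lemma~\ref{lem:Watson}, with parameter $T^{-\eps/2}R'$ and $\|\beta\|_1\lesssim1$, now give \eqref{eq:slice}.

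Next choose real even $\chi_1,\chi_*\in C_c^\infty(\RR)$ with $\chi_1=1$ near $0$ and $\chi_*(x)^2=\chi_1(x)^2-\chi_1(2x)^2$. For $\theta=1/2,1/4,\dots$ put $\chi_\theta(x)=\chi_*(\theta x)$. For dyadic $\theta\le1$ define
\[
F_\theta(s)=\frac1{2\pi}\int_\cT\chi_\theta(t/\nu_t)U(t)e^{its}\dd t.
\]
In this integral $\nu_t\asymp\theta T$, so only $\theta\gg1/R$ occur. By \eqref{eq:U0} and GLH, the integral of $U(t)^2$ over $\nu_t\asymp\theta T$ is $\lesssim\theta$. In particular $\|F_\theta\|_2^2\lesssim\theta$.

Let $t,t'\in\cT$ with $|t-t'|\le2B$, so that $\nu_t\asymp\nu_{t'}$. The quotient \eqref{eq:mediant} lies between $t/\nu_t$ and $t'/\nu_{t'}$, and these differ by $O(BT^2/\nu_t^3)$. So the value of $\chi_\theta^2$ at this quotient is $\chi_\theta(t/\nu_t)\chi_\theta(t'/\nu_{t'})+O(B/(T\theta^2))$, and the error vanishes unless $\nu_t\asymp\theta T$. It follows that
\begin{equation}\label{eq:positive}
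\cQ\big(\widehat\psi(\sigma)\chi_\theta(\xi/\sigma)^2\big)-\int\psi|F_\theta|^2\dd s\lesssim\frac B{T\theta}\ll\frac1R.
\end{equation}
By \eqref{eq:slice} and \eqref{eq:positive}, $\int\psi|F_\theta|^2\lesssim\theta/B$ for every wave of bandwidth $B\in[B_0,R\theta]$. Lemma~\ref{lem:local} then gives
\begin{equation}\label{eq:nonconc}
\int_{|s-s_0|\le1/(R\theta)}|F_\theta|^2\dd s\lesssim\frac1R.
\end{equation}

Finally, given $B\in[B_0,R]$, let $\theta_1$ be the least dyadic number with $\theta_1\ge B/R$. By Proposition~\ref{prop:compare}(a), it suffices to bound $\cQ(\widehat\psi)$. Insert
\[
1=\chi_1(\theta_1\xi/\sigma)^2+\sum_{\theta<\theta_1}\chi_\theta(\xi/\sigma)^2.
\]
The first term contributes $\lesssim1/R$ by \eqref{eq:slice}. In each of the $O(\log T)$ others we have $R\theta<B$. Thus $\psi$ is negligible outside $O(T^{\eps/2})$ intervals of length $1/B<1/(R\theta)$. By \eqref{eq:positive} and \eqref{eq:nonconc}, these terms also contribute $\lesssim1/R$.
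\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
We may assume $\eta\le\delta_0/2$. For $H\le2T^\eta$ the result follows from \eqref{eq:MV}. It remains to bound the integral over $H\le|t-T|\le2H$ for $T^\eta\le H\le T^{1-\eta}$, and to sum dyadically.

Take $\rho$ and $\eps$ as in Section~\ref{sec:reduction}, and take $C$ from Lemma~\ref{lem:amp}. By \eqref{eq:AFE} it suffices to bound $\int_{H/2\le|\tau|\le3H}|P_N(T+\tau)|^2\dd\tau$ for $N\le T^\eps\sqrt{TH}$. If $N<T^{-\eps}\sqrt{TH}$, the mean value theorem gives $\sqrt{TH}\,T^{-\eps+o(1)}$. Otherwise Proposition~\ref{prop:amp} and Lemma~\ref{lem:amp} give
\[
T^{1+\rho/2+o(1)}/Z=\sqrt{TH}\,T^{-\rho/2+o(1)}.
\]
So $\delta=\eps/2$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Assume $\kappa\le1$, and put $\eta=\kappa/10$ and $R=T^\eta$. In \eqref{eq:E}, use Theorem~\ref{thm:moment} for $H\le T^{1-\eta}$ and \eqref{eq:convex} for larger $H$. This gives $\cE(R)\ll T^{-4\delta}$ for some $\delta\in(0,\eta]$ depending only on $\kappa$.

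Put $B=T^\delta$. For $[a,b]\subset K$, let $\psi$ be a smooth majorant or minorant of $\mathbf 1_{[\log a,\log b]}$. We take it to agree with this indicator except within $1/B$ of the endpoints, and to satisfy $\psi^{(j)}\ll_jB^j$. Put $f=\psi(s)Rk(R\omega)\cos^2\omega$, so that $\|f\|_{C^1}\ll R^2$. Corollary~\ref{cor:strip} gives
\[
I(\psi)=2\int_\HH fu^2\dd\mu+O_K(T^{-\delta}).
\]

Replace $f$ by its average over balls of radius $r=T^{-\kappa/3}$. This changes $\int f\,(u^2-3/\pi)\dd\mu$ by $O_K(rR^2)$. The only elliptic point near the support of $f$ is $i$, which has order $2$. The balls whose centres are at distance more than $r$ from $i$ are injective, and they contribute $O_K(R^2r^{-2}\cD_X(u))$. The remaining balls lie in the ball of radius $2r$ about $i$. Apart from its centre, that ball is covered by four injective balls of radius $O(r)$ with $i$ on their boundaries. So the remaining balls contribute $O(R^2(r^2+\cD_X(u)))$.

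Altogether,
\[
\int_\HH f\,(u^2-3/\pi)\dd\mu\ll_KR^2T^{-\kappa/3}\le T^{-\delta}.
\]
Hence $I(\psi)=\frac6\pi\log(b/a)+O_K(T^{-\delta})$ for both choices of $\psi$. The theorem follows because $F^2\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\eps\le1$, and apply Theorem~\ref{thm:transfer} with $\kappa=\eps/10^{12}$. By \eqref{eq:HT} and Lemma~\ref{lem:count}, its hypotheses fail for $O_\eps(Y^\eps)$ forms with $T\le Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GLH}]
Use the notation of Section~\ref{sec:GLH}. Let $g$ be the indicator function of $[s_1,s_2]=[\log a,\log b]$, and define $g_B$ by $\widehat g_B(\sigma)=\widehat g(\sigma)\phi(\sigma/B)$. Then
\[
g=g_{B_0}+\sum_{B=2B_0,4B_0,\dots,R}(g_B-g_{B/2})+(g-g_R).
\]
The function $g_{B_0}$ may be cut off smoothly to $[s_1-1,s_2+1]$ at negligible cost. Corollary~\ref{cor:strip} and Lemma~\ref{lem:Watson} then give $I(g_{B_0})-\frac6\pi(s_2-s_1)\lesssim1/R$.

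Since $\widehat g(\sigma)=(e^{-i\sigma s_1}-e^{-i\sigma s_2})/(i\sigma)$, each $g_B-g_{B/2}$ is a difference of two waves of bandwidth $B$. By Proposition~\ref{prop:wave}, these terms contribute $\lesssim1/R$ in total.

Finally, $g-g_R\ll_A\sum_{j=1,2}(1+R|s-s_j|)^{-A}$. Proposition~\ref{prop:wave} and Lemma~\ref{lem:local}, with $G=F^2$, $m=1$ and $B=R$, give $\int_{|s-s_0|\le1/R}F^2\lesssim1/R$. Hence $I(g-g_R)\lesssim1/R$. Since $R=T^{1/4}$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
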